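\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\re}{Re}

\title[Zeros of holonomic sequences]{A polylogarithmic Skolem--Mahler--Lech theorem for all holonomic sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rubel asked whether the indices of the zero coefficients of a D-finite power series form a finite union of arithmetic progressions, up to a finite set. In general the exceptional set was known only to have Banach density zero. We prove that it has at most $(\log H)^{O(1)}$ elements in any interval of length $H$, for every D-finite series over every field of characteristic zero. We also prove a lower bound for the size of the coefficients outside a polylogarithmic set, and we disprove a conjecture of Bell, Burris and Yeats on zeros modulo $p$.
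\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a field of characteristic zero. A sequence $f:\NN\to K$ is \emph{holonomic} if, for all large $n$,
\begin{equation}\label{rec}
\sum_{j=0}^d p_j(n)f(n+j)=0,\qquad p_j\in K[x],\quad p_0p_d\ne0 .
\end{equation}
Equivalently, $\sum f(n)z^n$ is D-finite: it satisfies a linear differential equation over $K(z)$. When the $p_j$ are constant, the Skolem--Mahler--Lech theorem says that the zero set of $f$ is a finite union of arithmetic progressions and a finite set. Rubel \cite[Problem 16]{Rub} asked whether this holds for all holonomic sequences. Wibmer \cite{Wib} studied the question as a case of the dynamical Mordell--Lang conjecture for rational maps.

\subsection*{Previous results}
Rubel's question has a positive answer under special hypotheses. B\'ezivin and Laohakosol \cite{BL} impose conditions on the differential equation. Bell, Burris and Yeats \cite{BBY} treat the case where $p_0$ and $p_d$ are constant, and they show that their $p$-adic interpolation fails already for $\binom{2n}{n}$. The case of the series $(1-2\alpha z+z^2)^{-1/2}$ follows from the recent proofs of Stieltjes' conjectures on Legendre polynomials \cite{St1,St2}; see also \cite{St3}.

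For general $f$, B\'ezivin \cite{Bez} (under a regularity hypothesis) and Methfessel \cite{Met} showed that the zeros outside finitely many progressions have density zero. Bell, Ghioca and Tucker \cite{BGT} improved this to Banach density zero: an interval of length $H$ contains $o(H)$ of them. To my knowledge, no better general bound was known, even for algebraic power series.

\subsection*{New results}

\begin{thm}\label{main}
Let $f$ be a holonomic sequence over a field of characteristic zero. Then $\{n:f(n)=0\}$ is the union of finitely many arithmetic progressions and a set $Z$ with the following property. There is a constant $C$ such that
\[
\#(Z\cap I)\le C(\log H)^C
\]
for every interval $I$ of length $H\ge3$.
\end{thm}

Call $S\subset\NN$ \emph{thin} if $\#(S\cap[0,X])=O((\log X)^C)$ for some $C$. Over number fields we also control small values.

\begin{thm}\label{growth}
Let $K\subset\CC$ be a number field and let $f:\NN\to\CC$ satisfy \eqref{rec}. There are an integer $q\ge1$, depending only on $d$ and $[K:\QQ]$, and a constant $C$ such that
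\[
|f(n)|\ \ge\ \exp\big(-(\log n)^C\big)\max_{0\le j<d}|f(n+jq)|
\]
for all $n$ outside a thin set.
\end{thm}

Holonomic sequences form a ring, so Theorem \ref{main} has the following consequences.

\begin{cor}
\textup{(a)} Two holonomic sequences that agree on a set which is not thin, such as the primes or the $k$th powers, agree on an infinite arithmetic progression.

\textup{(b)} Let $A\in \mathrm{GL}_d(K(x))$, and take a well-defined orbit of the birational map $(x,v)\mapsto(x+1,A(x)v)$. The set of times at which it meets a given subvariety has the form described in Theorem \ref{main}.
\end{cor}

We do not prove that $Z$ is finite, so Rubel's question itself remains open. The constants $C$ depend on $f$ and are not computed. Section \ref{modp}, which is independent of the rest, disproves the conjecture of \cite[\S4]{BBY} on zeros modulo $p$.

\subsection*{Method}
The proof of Theorems \ref{main} and \ref{growth} uses no $p$-adic interpolation. A zero of $f$ gives an integer point very close to an analytic hypersurface, which is defined by truncating the divergent formal solutions of \eqref{rec}. We evaluate everything at a ``generic zero'', by means of an ultrafilter. If the zeros are not thin, the determinant method produces a \emph{derivation} on the resulting field (Section \ref{deriv}). We can then differentiate the equation $f(n)=0$, and a Wronskian must vanish. A difference analogue of the Siegel--Shidlovskii method (Section \ref{arith}) lets us transfer this vanishing to formal series, where it is impossible (Section \ref{formal}).

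The determinant method is due to Bombieri and Pila \cite{BP}. Its use with holomorphic approximation to obtain polylogarithmic bounds is inspired by Binyamini and Novikov \cite{BN}. The field $\Omega$ below is a variant of Robinson's asymptotic field, and the use of derivations is in the spirit of Ax \cite{Ax}. The two substantial results that we quote are the formal classification of difference systems and Baker's theorem.

\subsection*{Conventions}
We regard $\Qb$ as a subfield of $\CC$. For a field $F$ put $\cP_F=\bigcup_\rho F((x^{-1/\rho}))$. It carries the automorphism $\sigma:x\mapsto x+1$ and the derivation $g\mapsto g'=dg/dx$. We write $\deg g$ for the largest exponent occurring in $g$.

The letter $N$ denotes a large power of $2$, and $L=\log N$. When an integer $n$ is present, $N$ is determined by $N\le n<2N$. A quantity is \emph{moderate} if it is $O(\exp(L^C))$ for some $C$, and \emph{negligible} if it is $O(\exp(-L^C))$ for every $C$. In Sections \ref{asym}--\ref{core}, $K\subset\CC$ is a number field and $d\ge1$.

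\section{Formal solutions and asymptotics}\label{asym}

\subsection{The normal form}
Put $v(n)=(f(n),\dots,f(n+d-1))^{\mathsf T}$. Then \eqref{rec} reads $v(n+1)=A(n)v(n)$ for a companion matrix $A\in\mathrm{GL}_d(K(x))$. The Birkhoff--Turrittin classification \cite{Bir,Tur,Pra} gives $\rho\ge1$, a matrix $T\in\mathrm{GL}_d(\Qb((x^{-1/\rho})))$ and a block diagonal matrix
\[
E(x)=\bigoplus_j e^{Q_j(x)}x^{U_j},\qquad Q_j(x)=\mu_j(x\log x-x)+\ell_jx+\phi_j(x),
\]
such that
\begin{equation}\label{gauge}
AT=\sigma(T)B,\qquad\text{where } B=E(x+1)E(x)^{-1}.
\end{equation}
Here $\mu_j\in\rho^{-1}\ZZ$, $\lambda_j=e^{\ell_j}\in\Qb^\times$, and $U_j$ is a square matrix over $\Qb$. Each $\phi_j$ is a $\Qb$-linear combination of the $x^{a/\rho}$ with $0<a<\rho$. The triples $(\mu_j,\lambda_j,\phi_j)$ are distinct. The $j$th block of $B$ is the convergent series
\begin{equation}\label{Bj}
B_j=\lambda_jx^{\mu_j}\exp\Big(\mu_j\big((x+1)\log(1+\tfrac1x)-1\big)+\sigma\phi_j-\phi_j\Big)\,(1+\tfrac1x)^{U_j},
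\end{equation}
whose leading term is the scalar $\lambda_jx^{\mu_j}$.

The classification is usually stated over $\CC$. It descends to $\Qb$ as follows. The triples, and the eigenvalues of the $U_j$ modulo $\QQ$, are invariants of the system. They are therefore permuted by $\mathrm{Aut}(\CC/\Qb)$, and so are algebraic. With the $U_j$ in Jordan form, \eqref{gauge} is a linear system over $\Qb$ for the coefficients of $T$. Its solution space is finite-dimensional, so it has an invertible solution over $\Qb$.

Let $I_j$ be the projection onto the $j$th block, and put $U=\bigoplus U_j$. Since $A$ is a companion matrix,
\begin{equation}\label{rows}
(\text{row $a+1$ of }T)=\sigma(\text{row $a$ of }T)\,B\qquad(1\le a<d).
\end{equation}
Call the recurrence \emph{nondegenerate} if no quotient $\lambda_j/\lambda_l$ with $\mu_j=\mu_l$ is a root of unity other than $1$.

\subsection{Tame series}
Call $g=\sum_m g_mx^{-m/\rho}\in\cP_{\Qb}$ \emph{tame} if its coefficients lie in a number field and satisfy the following bound: as $M\to\infty$, a common denominator of the $g_m$ with $m\le M$, and all their conjugates, are at most $\exp(M(\log M)^{O(1)})$ in modulus.

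\begin{lem}\label{tame}
The tame series form a field $\cT$, stable under $\sigma$ and $d/dx$. It contains $\Qb(x)$, every element of $\cP_{\Qb}$ killed by a nonzero operator in $\cT[\sigma]$, and the entries of $B$ and $T$.
\end{lem}

\begin{proof}
Stability under sums, products, $\sigma$ and $d/dx$ is immediate. Let $\delta_M$ be a common denominator of $g_1,\dots,g_M$. There are at most $2^M$ tuples of positive integers $k_i$ with $\sum k_i\le M$. In each of them the $i$th largest entry is at most $M/i$. Hence
\begin{equation}\label{denom}
\prod_{i\le M}\delta_{\lfloor M/i\rfloor}\ \text{ is a common denominator of all the products }g_{k_1}g_{k_2}\cdots .
\end{equation}
It follows that $(1-g)^{-1}$ and $\exp g$ are tame when $g$ is a tame series, or a matrix of tame series, of negative degree. So $\cT$ is a field containing $\Qb(x)$, and by \eqref{Bj} it contains the entries of $B$.

Suppose that $\mathcal Lg=0$, where $0\ne\mathcal L=\sum a_j\sigma^j\in\cT[\sigma]$. Put $z=x^{-1/\rho}$ for a common $\rho$. Then
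\[
\mathcal Lz^m=z^m\sum_j a_j(1+jz^\rho)^{-m/\rho}=z^{m+\nu}\sum_{k\ge0}h_k(m)z^k,
\]
where the $h_k$ are polynomials of degree $O(k+1)$. They are not all zero, since $\ker\mathcal L$ is finite-dimensional, so we may choose $\nu$ with $h_0\ne0$. The coefficients of $h_0,\dots,h_M$ obey the tame bounds. For large $m$,
\[
g_m=-h_0(m)^{-1}\sum_{k\ge1}h_k(m-k)g_{m-k}.
\]
Iterating expresses $g_m$, for $m\le M$, as a sum of $O(2^M)$ terms of the form $\pm g_{m'}\prod_i h_{k_i}(m_i-k_i)/h_0(m_i)$. Here $m'=O(1)$, $\sum k_i\le M+O(1)$, and the $m_i\le M$ are distinct. The factors $h_0(m_i)$ contribute at most $M^{O(M)}$ to the common denominator and to the conjugates. The other denominators are controlled by \eqref{denom}. So $g$ is tame.

Finally $\sigma T=ATB^{-1}$. The shifts of an entry of $T$ thus lie in the $\cT$-span of the $d^2$ entries of $T$, and the previous paragraph applies.
\end{proof}

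For $g\in\cT$, let $g_N$ now denote the sum of the terms of $g$ of degree at least $-M_N$, where $M_N=L^{\log L}$. We regard $g_N$ as a holomorphic function on the disc $|x-3N/2|<N$. Since $(\log M_N)^{O(1)}=o(L)$,
\begin{equation}\label{coef}
\text{the coefficient of $x^{-t}$ in $g$ is at most $N^{o(|t|+1)}$, uniformly for $t\le3M_N$.}
\end{equation}
Summing geometric series gives the following facts, uniformly on the disc. If $g\ne0$, then $g_N$ is asymptotic to the leading term of $g$. The differences
\[
(gh)_N-g_Nh_N,\qquad (g')_N-(g_N)',\qquad (\sigma g)_N(x)-g_N(x+1),\qquad g_{2N}-g_N
\]
are $O(N^{-M_N/2})$, hence negligible. If $g$ converges near infinity, then $g-g_N$ is also negligible.

\subsection{Actual solutions}
A \emph{level} is a nonempty set $J$ of indices for which the functions $\re Q_j$, $j\in J$, all equal the same function $R$ on $x>0$. The $\mu_j$, $j\in J$, are then equal. We write $Q_j=R+i\vartheta_j$, where $\vartheta_j$ is a real linear combination of the $x^{a/\rho}$ with $0<a\le\rho$. Put $I_J=\sum_{j\in J}I_j$. For $c\in I_J\CC^d$ define
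\[
\Phi_{N,c}(n)=T_N(n)\sum_{j\in J}e^{i\vartheta_j(n)}n^UI_jc .
\]
If $\|c\|=1$, the norm of this vector lies between $N^{-O(1)}$ and $N^{O(1)}$.

\begin{lem}\label{lev}
If $f$ is a complex solution of \eqref{rec} that is not eventually zero, there are a level $J$ and a nonzero $c\in I_J\CC^d$ such that $e^{-R(n)}v(n)-\Phi_{N,c}(n)$ is negligible.
\end{lem}

\begin{proof}
This is Levinson's argument; compare \cite{BeL}. The vector $w(n)=T_N(n)^{-1}v(n)$ satisfies
\begin{equation}\label{pert}
w(n+1)=(B(n)+\epsilon(n))w(n),
\end{equation}
where the matrix $\epsilon(n)$ is negligible. Fix $j$ and $c\in I_j\CC^d$. Let $P_-$ be the sum of the $I_l$ with $\re(Q_l-Q_j)\to-\infty$, and put $P_+=1-P_-$. For the other $l$, the function $\re(Q_l-Q_j)$ is eventually nondecreasing. Any solution of
\begin{align*}
w(n)=E(n)c&+\sum_{n_0\le m<n}E(n)P_-E(m+1)^{-1}\epsilon(m)w(m)\\
&-\sum_{m\ge n}E(n)P_+E(m+1)^{-1}\epsilon(m)w(m)
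\end{align*}
solves \eqref{pert}. In terms of $\tilde w=e^{-Q_j}w$, the kernels of the two sums are bounded respectively by
\[
m^{O(1)}\|\epsilon(m)\|\exp\big(-\gamma(n^{1/\rho}-m^{1/\rho})\big)\quad\text{and}\quad m^{O(1)}\|\epsilon(m)\|,
\]
for some $\gamma>0$. For large $n_0$, the right side is therefore a contraction in the norm $\sup_n n^{-\|U\|}\|\tilde w(n)\|$. At its fixed point both sums are $e^{Q_j(n)}$ times a negligible vector; for the first sum, split at $m=n/2$.

Extend by linearity to get a solution $w_c$ for each $c\in\CC^d$. Given $c\ne0$, let $J$ consist of those $j$ with $I_jc\ne0$ for which $\re Q_j$ is eventually largest. Then $e^{-R}(w_c-EI_Jc)$ is negligible. In particular $w_c\ne0$. So every solution of \eqref{pert} is some $w_c$, and multiplying by $T_N(n)$ proves the lemma.
\end{proof}

The main work is the following statement, which is proved in Sections \ref{formal}--\ref{core}.

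\begin{prop}\label{key}
Suppose that \eqref{rec} is nondegenerate, and let $J$ be a level. There is a constant $C$ such that, for all large $N$ and all unit vectors $c\in I_J\CC^d$, the first coordinate of $\Phi_{N,c}(n)$ has modulus at most $\exp(-L^C)$ for at most $L^C$ integers $n\in[N,2N)$.
\end{prop}

\section{A formal Wronskian}\label{formal}

Let $\cH$ be the set of $g\in\cP_{\Qb}$ killed by a nonzero operator in $\Qb(x)[\sigma]$. Equivalently, the shifts of $g$ span a finite-dimensional space over $\QQ(x)$. This set is a ring, stable under $\sigma$ and $d/dx$. Let $\cG$ be its fraction field. By Lemma \ref{tame}, $\cG\subset\cT$.

\begin{lem}\label{regular}
$\Qb(x)$ is algebraically closed in $\cG$.
\end{lem}

\begin{proof}
The field $\cG$ is a union of finitely generated extensions of $\Qb(x)$ on which $\sigma$ is an automorphism. The algebraic closure of $\Qb(x)$ in one of them is a finite extension stable under $\sigma$. Its set of branch points in $\mathbb A^1$ is finite and invariant under translation by $1$, hence empty. So the extension is trivial.
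\end{proof}

Thus $\cG/\Qb(x)$ is a regular extension. We shall use the standard fact that a regular extension is linearly disjoint from every extension from which it is free, that is, algebraically independent \cite[Ch.~VIII, \S4]{Lang}.

Let $\eta\in x^{-1}\QQ[[1/x]]$ solve $\sigma\eta-\eta=\log(1+1/x)-1/x$. It exists because the right side has degree $-2$. Put
\[
\Pi_j=TI_jT^{-1},\qquad \Gamma=\bigoplus_j(\mu_j\eta+\phi_j'+U_j/x),\qquad \Xi=T'T^{-1}+T\Gamma T^{-1}.
\]
The matrix $B$ commutes with $I_j$ and $\sigma\Gamma$, and $\sigma\Gamma-B^{-1}B'=\Gamma-\sum\mu_jI_j/x$. So \eqref{gauge} gives
\[
\sigma\Pi_j=A\Pi_jA^{-1},\qquad \sigma\Xi=A'A^{-1}+A\Big(\Xi-\sum_j\mu_j\Pi_j/x\Big)A^{-1}.
\]
Hence \emph{the entries of $\Pi_j$ and $\Xi$ lie in $\cH$}.

Fix a level $J$. Put $\Pi_J=\sum_{j\in J}\Pi_j$, and let $d_J$ be its rank. Given elements $\xi_j$, $j\in J$, of a differential ring containing $\cG$, with derivation $\partial$, define row vectors
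\begin{equation}\label{ua}
u_0=(1,0,\dots,0),\qquad u_{a+1}=\partial u_a+u_a\Big(\Xi+\sum_{j\in J}\xi_j\Pi_j\Big).
\end{equation}

\begin{lem}\label{cyclic}
Suppose that $\xi_j\in\cP_\CC$ and that $\deg(\xi_j+\phi_j'-\xi_l-\phi_l')>-1$ for all distinct $j,l\in J$. Then the rows $u_a\Pi_J$, $0\le a<d_J$, are linearly independent over $\cP_\CC$.
\end{lem}

\begin{proof}
Let $V_j$ be the space of row vectors over $\cP_\CC$ supported on block $j$. Make it a differential module by
\[
\nabla s=s'+s(\omega_j+U_j/x),\qquad \omega_j=\mu_j\eta+\phi_j'+\xi_j.
\]
Put $t_j=u_0TI_j$ and $t=\sum_{j\in J}t_j$. By induction, $u_a\Pi_JT=\nabla^at$. So it suffices to show that $t$ generates the module $\bigoplus_{j\in J}V_j$.

First, $t_j$ generates $V_j$. The submodules of $V_j$ do not depend on the scalar $\omega_j$, so here we may take $\omega_j=0$. Taylor's formula then reads
\[
\sum_{a\ge0}\nabla^as/a!=\sigma(s)(1+1/x)^{U_j},
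\]
where the series converges $x^{-1}$-adically. Subspaces are closed, so by \eqref{Bj} every submodule is stable under $s\mapsto\sigma(s)B_j$. By \eqref{rows}, the submodule generated by $t_j$ contains all rows of $TI_j$. These rows span $V_j$.

The composition factors of $V_j$ have rank one, with operators $d/dx+\omega_j+\alpha/x$, where $\alpha$ is an eigenvalue of $U_j$. Two rank one modules are isomorphic only if their operators differ by a logarithmic derivative, and a logarithmic derivative has degree at most $-1$. By hypothesis, then, distinct $V_j$ have no common composition factor. A submodule of $\bigoplus V_j$ that surjects onto every $V_j$ therefore has full length.
\end{proof}

\section{Arithmetic independence at a generic integer}\label{arith}

Fix an ultrafilter $\cU$ on $\NN$ that contains no thin set. ``Almost all $n$'' means all $n$ in some member of $\cU$.

Consider the ring of complex sequences $(a_n)$ such that, for some $C$, we have $|a_n|\le\exp(L^C)$ for almost all $n$. Let $\Omega$ be its quotient by the ideal of sequences such that, for every $C$, we have $|a_n|\le\exp(-L^C)$ for almost all $n$. Then $\Omega$ is a field containing $\CC$.

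A sequence of integers is zero in $\Omega$ only if it vanishes for almost all $n$. Let $\QQ_\cU\subset\Omega$ be the field of quotients of moderate integer sequences. The map $g\mapsto(g_N(n))_n$ embeds $\cT$ in $\Omega$, and we identify $\cT$ with its image. In particular $x$ is the sequence $(n)$, and $\QQ(x)\subset\QQ_\cU$.

\begin{lem}\label{baker}
The fields $\Qb$ and $\QQ_\cU$ are linearly disjoint over $\QQ$. The number $\pi$ is transcendental over $\QQ_\cU$. So is $\ell/(2\pi i)$, if $e^\ell$ is algebraic and not a root of unity.
\end{lem}

\begin{proof}
The first claim is Liouville's inequality. For the others we use Baker's theorem \cite[Theorem 3.1]{Bak}. It says that, for fixed logarithms of algebraic numbers $\alpha_j$, a nonzero form $\beta_0+\sum\beta_j\log\alpha_j$ has modulus at least $h^{-O(1)}$, if the $\beta_j$ are algebraic of bounded degree and of naive height at most $h\ge2$.

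Let $\gamma$ be $\pi$ or $\ell/(2\pi i)$. It is transcendental, by Lindemann's theorem or by the Gelfond--Schneider theorem. Apply Baker's theorem to each linear factor of a nonzero integer polynomial $P$ of bounded degree and height at most $h$. This gives $|P(\gamma)|\ge h^{-O(1)}$, which is not negligible when $h$ is moderate.
\end{proof}

\begin{prop}\label{siegel}
In $\Omega$, the fields $\cG$ and $\Qb\,\QQ_\cU$ are linearly disjoint over $\Qb(x)$.
\end{prop}

\begin{proof}
Let $V\subset\QQ((1/x))$ be a $\sigma$-stable $\QQ(x)$-space with finite basis $G_1,\dots,G_s$. In Steps 1--3 we show that the $G_i$ are linearly independent over $\QQ_\cU$, following the method of Siegel and Shidlovskii \cite{Shi}. We may assume $s\ge2$. Implied constants depend on the $G_i$.

\emph{Step 1: auxiliary forms.} Let $D$ be a large integer. We seek $P_i\in\ZZ[x]$ of degree at most $D$, not all zero, such that
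\[
\Psi=\sum_iP_iG_i\quad\text{satisfies}\quad\deg\Psi\le-(s-\tfrac32)D .
\]
This imposes $(s-\frac12)D+O(1)$ linear equations on $s(D+1)$ unknowns. The $G_i$ are tame, so Siegel's lemma gives a solution with coefficients at most $\exp(D(\log D)^{O(1)})$. For a fixed nonzero $\delta\in\ZZ[x]$ we can write
\[
\delta\,\sigma^a\Psi=\sum_iP_{ai}G_i\qquad(0\le a<s).
\]
Here the $P_{ai}\in\ZZ[x]$ have degree at most $D+O(1)$ and coefficients at most $\exp(D(\log D)^{O(1)})$.

\emph{Step 2: $\det(P_{ai})\ne0$ for large $D$.} Regard $V$ as a difference module over $\QQ(x)$. For each of its composition factors $S$, fix a nonzero $h_S\in S$. The $\QQ$-space $\mathrm{Hom}(S,V)$ of module homomorphisms is finite-dimensional. Hence so is $V_0=\sum_S\mathrm{Hom}(S,V)h_S$. Every nonzero submodule of $V$ contains a simple submodule, and so contains a nonzero $h\in V_0$. For all nonzero $h\in V_0$ we have $\deg h\ge-O(1)$, and the coordinates of $h$ in the basis $(G_i)$ have degree at most $O(1)$.

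Apply this to the submodule generated by $\Psi\ne0$. If its dimension is $s'$, then the $\delta\sigma^a\Psi$ with $a<s'$ form a basis. By Cramer's rule, the coordinates of $h$ in this basis have degree at most $(s'-1)D+O(1)$. Thus
\[
-O(1)\le\deg h\le(s'-1)D-(s-\tfrac32)D+O(1).
\]
For large $D$ this forces $s'=s$, as claimed.

\emph{Step 3: independence.} Suppose that $\sum b_iG_i=0$ in $\Omega$, where the $b_i$ are moderate integer sequences, not all zero in $\Omega$. Take $D=\lceil L^C\rceil$, with $C\ge1$ so large that $|b_i(n)|\le e^D$ for almost all $n$. For each $N$ the polynomial $\det(P_{ai})$ has $O(D)$ roots. So the integer matrix $(P_{ai}(n))$ is nonsingular for $n$ outside a thin set. For almost all $n$ we can replace one of its rows by $(b_i(n))$ and keep it nonsingular. The new determinant has modulus at least $1$.

Multiply the first column by $G_{1,N}(n)$, and add to it $G_{i,N}(n)$ times column $i$ for each $i>1$. In the replaced row, the first entry becomes at most $N^{-sD}$ for almost all $n$, and the other entries are at most $N^{o(D)}$. In each remaining row, the first entry is the value at $n$ of $\sum_iP_{ai}G_{i,N}$. Since $D=o(M_N)$, this Laurent polynomial has degree at most $-(s-\frac32)D+O(1)$. By \eqref{coef}, its coefficient of $x^{-t}$ is at most $N^{o(D+t)}$. Its value is therefore at most $N^{-(s-3/2)D+o(D)}$. The other entries of these rows are at most $N^{D+o(D)}$. Expansion along the first column gives
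\[
|G_{1,N}(n)|\le N^{-sD+(s-1)D+o(D)}+N^{-(s-3/2)D+(s-2)D+o(D)}=N^{-D/2+o(D)}.
\]
This contradicts $|G_{1,N}(n)|\ge N^{-O(1)}$.

\emph{Step 4: conclusion.} We have shown that $\cH_0=\cH\cap\QQ((1/x))$ is linearly disjoint from $\QQ_\cU$ over $\QQ(x)$. Write an element of $\cH$ as $\sum_\omega\sum_{0\le a<\rho}\omega x^{a/\rho}g_{\omega,a}$, where $\omega$ runs through a basis of a number field and $g_{\omega,a}\in\QQ((1/x))$. The projections onto the summands are $\QQ(x)$-linear and commute with $\sigma$. So $x^{a/\rho}g_{\omega,a}\in\cH$, and its $\rho$th power lies in $\cH_0$. Thus $\cG$ is algebraic over the fraction field of $\cH_0$. It follows that $\cG$ is free from $\Qb\,\QQ_\cU$ over $\Qb(x)$. Lemma \ref{regular} now gives linear disjointness.
\end{proof}

\section{Many integer points produce a derivation}\label{deriv}

\subsection{An approximation lemma}
Let $\DD(\varrho)\subset\CC^k$ be the closed polydisc of radius $\varrho$ about $0$.

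\begin{lem}\label{rank}
For each $k$ there is a constant $\kappa$ with the following property. Let $1\le s\le k$, and let $W\ge\Theta\ge\kappa$ with $W$ an integer. Let $F_1,\dots,F_s$ be holomorphic and bounded by $1$ on $\DD(0.9)$. Let $S\subset\DD(0.5)$ be a finite set on which
\[
|F_i|\le e^{-5W}\ \ (1\le i\le s),\qquad \big|\det(\partial F_i/\partial w_j)_{i,j\le s}\big|\ge e^{-\Theta}.
\]
Then there is a subspace $\mathcal V\subset\CC^S$ of dimension at most $\kappa\,\Theta^kW^{k-s}$ such that every holomorphic $\varphi$ bounded by $1$ on $\DD(0.9)$ is within $e^{-W}$ of an element of $\mathcal V$, uniformly on $S$.
\end{lem}

\begin{proof}
Implied constants depend only on $k$. We deform $F$ to a polynomial map of low degree, and follow the points of $S$ along the deformation.

Let $F_i^0$ be the Taylor polynomial of $F_i$ of total degree less than $m$, plus the term $e^{-6\Theta}w_i^m$. Choose $m=O(\Theta)$ so that $|F_i-F_i^0|\le e^{-5\Theta}$ on $\DD(0.8)$. Put $F^t=F^0+t(F-F^0)$. Write $w=(w',w'')\in\CC^s\times\CC^{k-s}$, and put $\Delta(t,w)=\det(\partial F^t/\partial w')$.

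Fix $a\in S$ and let $Y=(\partial F/\partial w')(a)$, so that $\|Y^{-1}\|=O(e^\Theta)$. For $|t|\le9$, consider the map
\[
w'\mapsto w'-Y^{-1}F^t(w',a'')
\]
on the ball $\|w'-a'\|\le e^{-2\Theta}$. Its derivative is $O(e^{-\Theta})$, and it moves the centre by $O(e^{-4\Theta})$. So it is a contraction of the ball. Its fixed point gives $a(t)\in\DD(0.6)$, holomorphic in $t$, with
\[
F^t(a(t))=0,\qquad |\Delta(t,a(t))|\ge\tfrac12e^{-\Theta},\qquad a(1)=a+O(e^{\Theta-5W}).
\]
Cauchy's estimate on $|t|\le9$ gives
\begin{equation}\label{taylor}
\varphi(a)=\sum_{j=0}^W\frac1{j!}\frac{d^j}{dt^j}\varphi(a(t))\Big|_{t=0}+O(e^{-2W}).
\end{equation}

Differentiate the identity $F^t(a(t))=0$. We find that $d/dt$ acts along $(t,a(t))$ as $\Delta^{-1}\delta$, where
\[
\delta=\Delta\,\partial_t-\big(\mathrm{adj}(\partial F^t/\partial w')\,(F-F^0)\big)\cdot\partial_{w'} .
\]
This vector field does not depend on $a$. The $j$th derivative in \eqref{taylor} is therefore $(\varphi_j/\Delta^{2j})(0,a(0))$, where
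\[
\varphi_0=\varphi,\qquad \varphi_{j+1}=\Delta\,\delta\varphi_j-2j\,\varphi_j\,\delta\Delta .
\]
On $\{|t|\le1\}\times\DD(0.8)$, the coefficients of $\delta$ and the function $\delta\Delta$ are $O(1)$. Apply Cauchy's estimate, shrinking all radii by $1/(10W)$ at each step. This gives $|\varphi_j(0,w)|\le O(W)^j$ on $\DD(0.7)$ for $j\le W$. Hence
\[
\psi(w)=\sum_{j=0}^W\varphi_j(0,w)\Delta(0,w)^{2W-2j}/j!
\]
is bounded by $e^{O(W)}$ on $\DD(0.7)$, and
\[
\varphi(a)=\psi(a(0))\,\Delta(0,a(0))^{-2W}+O(e^{-2W})\qquad(a\in S).
\]
This remains true when $\psi$ is replaced by its Taylor polynomial of a suitable degree $D=O(\Theta W)$.

At the points $a(0)$, the equations $F_i^0=0$ express each $w_i^m$, $i\le s$, as a polynomial of lower total degree. So we need only the monomials of degree at most $D$ whose first $s$ exponents are less than $m$. There are at most $m^s(D+1)^{k-s}=O(\Theta^kW^{k-s})$ of them. Let $\mathcal V$ be spanned by their values at $a(0)$, multiplied by $\Delta(0,a(0))^{-2W}$.
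\end{proof}

\subsection{The derivation}
Keep $\cU$ and $\Omega$ as in Section \ref{arith}, and fix a level $J$. Put $k=1+|J|$, and use coordinates $z=(z_1,\dots,z_k)=(x,(y_j)_{j\in J})$ on $\CC^k$. Let $z(n)\in\ZZ^k$ be the point with $x=n$ and with $y_j$ an integer nearest to $\vartheta_j(n)/2\pi$. The functions
\[
w=\Big(\frac{x-3N/2}{N},\ \Big(y_j-\frac{\vartheta_j(x)}{2\pi}\Big)_{j\in J}\Big)
\]
identify a domain $\mathcal D_N\subset\CC^k$ with the open unit polydisc. We have $z=O(N)$ on $\mathcal D_N$, and $w(z(n))\in\DD(0.5)$.

Let $\mathcal A$ be the ring of families $F=(F_N)$ of holomorphic functions on $\mathcal D_N$ whose supremum on $w\in\DD(\varrho)$ is moderate for each $\varrho<1$. This ring is stable under the operators $\partial_i=\partial/\partial z_i$. Put
\[
\ev F=(F_N(z(n)))_n\in\Omega,
\]
and let $\mathcal F$ be the fraction field of $\ev\mathcal A$. It contains $\CC$ and $\cT$.

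Let $\mathcal B\subset\mathcal A$ consist of the families of polynomials in $\ZZ[z]$ with degree $L^{O(1)}$ and moderate coefficients. Let $\cK_0\subset\QQ_\cU$ be the fraction field of $\ev\mathcal B$. Cramer's rule gives the following fact.

\begin{itemize}
\item[$(*)$] Let $S\subset\NN$. Suppose that for each $N$ some nonzero complex polynomial of degree $L^{O(1)}$ vanishes at $z(n)$ for all $n\in S\cap[N,2N)$. Then these polynomials can be chosen to form a member of $\mathcal B$, without raising their degrees or using new variables.
\end{itemize}

Call a set of coordinates \emph{free} if $\ev P\ne0$ for every $P\in\mathcal B$ that involves only those coordinates and has all $P_N\ne0$. The set $\{x\}$ is free, because $\cU$ contains no thin set. After renumbering, let $\{z_1=x,z_2,\dots,z_r\}$ be a maximal free set.

Let $i>r$. There are $S\in\cU$ and $P_i\in\mathcal B$, in the variables $z_1,\dots,z_r,z_i$, such that each $P_{i,N}$ is nonzero and vanishes at $z(n)$ for $n\in S\cap[N,2N)$. By $(*)$ we may take each $P_{i,N}$ of minimal degree, hence squarefree. By freeness, $P_{i,N}$ involves $z_i$ for almost all $n$. The resultant of $P_{i,N}$ and $\partial_iP_{i,N}$ with respect to $z_i$ is then a nonzero polynomial in $z_1,\dots,z_r$. Resultants of members of $\mathcal B$ lie in $\mathcal B$, so freeness gives
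\[
\ev\partial_iP_i\ne0\qquad(i>r).
\]

\begin{prop}\label{der}
The formula
\[
\partial(\ev F)=\ev\partial_1F-\sum_{i>r}\frac{\ev\partial_1P_i}{\ev\partial_iP_i}\,\ev\partial_iF
\]
defines a derivation of $\mathcal F$. It kills $\CC$, acts as $d/dx$ on $\cT$, and preserves $\cK_0$.
\end{prop}

\begin{proof}
We need only show that the right side vanishes when $\ev F=0$. The right side is a linear form in the gradient of $F$, and it kills the gradients of $P_{r+1},\dots,P_k$, which are linearly independent over $\Omega$.

Suppose that $\ev F=0$ and that the right side is nonzero. Then the $s=k-r+1$ functions $F,P_{r+1},\dots,P_k$ have linearly independent gradients over $\Omega$. The same holds in the coordinates $w$. Divide these functions by a moderate constant so that they are bounded by $1$ on $\DD(0.9)$. For some $C_1\ge1$, a fixed $s\times s$ Jacobian minor then has modulus at least $e^{-\Theta}$ at $z(n)$ for almost all $n$, where $\Theta=L^{C_1}$. Put
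\[
D=\lceil L^{kC_1+k}\rceil,\qquad W=\lceil6rDL\rceil,\qquad \nu=D^r .
\]
All $s$ functions vanish in $\Omega$. So there is $S\in\cU$ such that the hypotheses of Lemma \ref{rank} hold at the points $z(n)$, $n\in S\cap[N,2N)$. For large $N$, the lemma gives a space of dimension at most $\kappa\,\Theta^kW^{r-1}\le\nu/2$.

Consider the $\nu$ monomials in $z_1,\dots,z_r$ with all exponents less than $D$. They are bounded on $\mathcal D_N$ by $b=N^{2rD}$. Form the matrix of their values at any $\nu$ of these points. It is within $be^{-W}$, entry by entry, of a matrix of rank at most $\nu/2$. So all its singular values are at most $\nu b$, and at least half of them are at most $\nu be^{-W}$. Its determinant is an integer of modulus at most $(\nu be^{-W/2})^\nu<1$, hence zero.

Thus a nonzero combination of these monomials vanishes at $z(n)$ for all $n\in S\cap[N,2N)$. By $(*)$, this contradicts the freeness of $z_1,\dots,z_r$.
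\end{proof}

\subsection{Expansion at infinity}
Put $\cK=\Qb\,\cK_0$ and $\cR=\cK\cG$. These are differential subfields of $\mathcal F$. Let $\cP_\CC^\cU$ be the ordinary ultrapower of $\cP_\CC$, with $d/dx$ acting componentwise. Its field of constants is the algebraically closed field $\CC^\cU$.

\begin{prop}\label{embed}
There is a differential embedding $\iota:\cR\to\cP_\CC^\cU$ that restricts to the diagonal embedding on $\cG$. Every constant of $\cR$ lies in $\cK$.
\end{prop}

\begin{proof}
For almost all $n$, the equations $P_{i,N}=0$, $i>r$, define near $z(n)$ a graph $\zeta_n$ over the variables $z_1,\dots,z_r$. Its components are holomorphic germs, algebraic over $\QQ(z_1,\dots,z_r)$. We claim that, for $P\in\mathcal B$,
\begin{equation}\label{generic}
\ev P=0\iff P_N\circ\zeta_n=0\ \text{ for almost all }n .
\end{equation}
The implication from right to left is clear. For the converse, eliminate $z_{r+1},\dots,z_k$ from $t-P_N$ by successive resultants with the $P_{i,N}$. Then remove any factor that is a power of $t$. We obtain $\chi_N\in\ZZ[z_1,\dots,z_r][t]$ of degree $L^{O(1)}$, with moderate coefficients and with $\chi_N(0)\ne0$. Whenever $P_N\circ\zeta_n$ is nonzero, it is a root of $\chi_N$. If also $P_N(z(n))=0$, then $\chi_N(0)$ vanishes at $z(n)$. By freeness this cannot hold for almost all $n$, which proves \eqref{generic}.

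Send $z_1$ to $x$, and send $z_2,\dots,z_r$ to algebraically independent complex numbers. This extends to an embedding $\iota_n$ of the field $\QQ(\zeta_n)$ into the algebraic closure $\overline{\CC(x)}\subset\cP_\CC$. Derivations extend uniquely to algebraic extensions, so $\iota_n$ carries $\partial/\partial z_1$ to $d/dx$. By \eqref{generic} and the chain rule,
\[
\iota(\ev P)=(\iota_n(P_N\circ\zeta_n))_n
\]
defines a differential embedding of $\cK_0$. By Lemma \ref{baker} it extends $\Qb$-linearly to $\cK$. By Proposition \ref{siegel} it extends $\cG$-linearly to the ring $\cK[\cG]\cong\cK\otimes_{\Qb(x)}\cG$.

Inside $\cP_\CC$, the field $\cG\subset\cP_{\Qb}$ is linearly disjoint from $\CC(x)$ over $\Qb(x)$. It is therefore free from $\overline{\CC(x)}$, and by Lemma \ref{regular} it is linearly disjoint from $\overline{\CC(x)}$. Hence $\iota$ is injective on $\cK[\cG]$ and extends to $\cR$.

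Finally, let $u\in\cR$ be a constant. Write $u=\sum a_iG_i/\sum b_iG_i$, where $a_i,b_i\in\cK$ and the $G_i\in\cG$ are linearly independent over $\Qb(x)$. Since $\iota(u)\in\CC^\cU$, the same linear disjointness gives $\iota(a_i)=\iota(u)\iota(b_i)$ for every $i$. So $u=a_i/b_i$ for some $i$, and $u\in\cK$.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{core}

Suppose that the proposition fails. Then there are $N_1<N_2<\cdots$, unit vectors $c_{N_\nu}\in I_J\CC^d$, and sets $S_\nu\subset[N_\nu,2N_\nu)$ with $|S_\nu|>(\log N_\nu)^\nu$, such that the first coordinate of $\Phi_{N,c_N}(n)$ has modulus at most $\exp(-L^\nu)$ on $S_\nu$. For the other $N$, choose the unit vector $c_N$ arbitrarily. The set $\bigcup S_\nu$ is not thin, and a finite union of thin sets is thin. So there is an ultrafilter $\cU$ that contains $\bigcup S_\nu$ and no thin set. We apply Sections \ref{arith} and \ref{deriv} to it.

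\emph{Step 1: the Wronskian vanishes in $\Omega$.} Put $\tau=2\pi i$. The family
\[
T_N(x)\sum_{j\in J}e^{i\vartheta_j(x)-\tau y_j}x^UI_jc_N
\]
lies in $\mathcal A^d$, and its value at $z(n)$ is $\Phi_{N,c_N}(n)$. Let $\mathbf v\in\mathcal F^d$ be its image under $\ev$. Then
\[
\mathbf v\ne0,\qquad u_0\mathbf v=0,\qquad \Pi_J\mathbf v=\mathbf v .
\]
Write $y_j$ also for $\ev y_j\in\cK_0$. The function $i\vartheta_j'-\ell_j-\phi_j'$ and the number $\mu_j$ are independent of $j\in J$. Hence, for some scalar $s\in\mathcal F$,
\[
\partial\mathbf v=\Big(\Xi+\sum_{j\in J}\xi_j\Pi_j+s\Big)\mathbf v,\qquad\text{where }\xi_j=\ell_j-\tau\,\partial y_j .
\]
Define the rows $u_a$ by \eqref{ua}. Differentiating $u_a\mathbf v=0$ gives $u_{a+1}\mathbf v=0$. So every row $u_a\Pi_J$ kills both $\mathbf v$ and $\ker\Pi_J$. Therefore
\begin{equation}\label{minors}
\text{all $d_J\times d_J$ minors of the matrix }(u_a\Pi_J)_{0\le a<d_J}\text{ vanish.}
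\end{equation}

\emph{Step 2: the constants.} Let $C_0$ be the field of constants of $\cR$, and let $C_1$ be the ring generated over $C_0$ by $\tau^{\pm1}$ and the $\ell_j$. The identities \eqref{minors} take place in $\cR[C_1]$. A differential field is linearly disjoint, over its constants, from the constants of any differential extension. So $\cR[C_1]\cong\cR\otimes_{C_0}C_1$. Every homomorphism $\theta:C_1\to\CC^\cU$ that extends $\iota|_{C_0}$ thus combines with $\iota$ to give a differential homomorphism
\[
\theta:\cR[C_1]\to\cP_\CC^\cU .
\]
We choose $\theta$ so that Lemma \ref{cyclic} applies. For distinct $j,l\in J$, define an exponent $t>-1$ and an element $\gamma_{jl}\in C_1$ as follows.
\begin{itemize}
\item If $\phi_j\ne\phi_l$, choose a nonzero term $bx^t$ of $\phi_j'-\phi_l'$, and put $\gamma_{jl}=b/\tau$. Here $-1<t<0$.
\item If $\phi_j=\phi_l$, put $t=0$ and $\gamma_{jl}=(\ell_j-\ell_l)/\tau$. Here $\lambda_j\ne\lambda_l$, so by nondegeneracy $\lambda_j/\lambda_l$ is not a root of unity.
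\end{itemize}
By Proposition \ref{embed}, $C_0\subset\Qb\,\QQ_\cU$. So by Lemma \ref{baker}, each $\gamma_{jl}$ is transcendental over $C_0$. Let $\beta_{jl}\in\CC^\cU$ be the coefficient of $x^t$ in $\iota(\partial y_j-\partial y_l)$. Then the coefficient of $x^t$ in $\theta(\xi_j)+\phi_j'-\theta(\xi_l)-\phi_l'$ is
\begin{equation}\label{lead}
\theta(\tau)\big(\theta(\gamma_{jl})-\beta_{jl}\big).
\end{equation}

Extend $\iota|_{C_0}$ to an embedding of the fraction field of $C_1$ into an extension of $\CC^\cU$, sending a transcendence basis over $C_0$ to elements algebraically independent over $\CC^\cU$. The images of the $\gamma_{jl}$ are then transcendental over $\CC^\cU$, so $\gamma_{jl}-\beta_{jl}\ne0$ there. By the Nullstellensatz, the finitely generated algebra $\CC^\cU[C_1,\prod(\gamma_{jl}-\beta_{jl})^{-1}]$ has a $\CC^\cU$-algebra homomorphism to $\CC^\cU$. This gives a $\theta$ for which all the quantities \eqref{lead} are nonzero.

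\emph{Step 3: contradiction.} For almost all $n$, the $n$th components of the $\theta(\xi_j)$ are elements of $\cP_\CC$ that satisfy the hypothesis of Lemma \ref{cyclic}. Applying $\theta$ to \eqref{minors} shows that, for almost all $n$, they violate its conclusion. \qed

\section{Proofs of Theorems \ref{main} and \ref{growth}}

\subsection{Nondegenerate recurrences over number fields}\label{nondeg}
Let $f$ be a complex solution, not eventually zero, of a nondegenerate recurrence over a number field. Take $J$ and $c$ from Lemma \ref{lev}. Apply Proposition \ref{key} and sum over $N$. For some $C$ we obtain
\begin{equation}\label{lower}
|f(n)|\ge\exp(-(\log n)^C)\,\|v(n)\|>0\qquad\text{for $n$ outside a thin set.}
\end{equation}

Next we bound the number of zeros in $[n_0,n_0+H)$. We may assume that $H$ is a large power of $2$. Let $C'\ge2$ be a constant, to be chosen. If $n_0\le\exp((\log H)^{C'})$, then \eqref{lower} gives the bound $(\log H)^{O(1)}$.

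Otherwise let $N\le n_0<2N$, so that $H+d\le N^{1/(4\rho)}$. By Lemma \ref{lev} there is a constant $b$, depending only on $f$, such that $e^{-R(n)}|f(n)|\ge N^{-b}$ for some $n\in[n_0,n_0+d)$. Put $\hat\lambda_j=\lambda_j/|\lambda_j|$, an algebraic number. Up to a negligible error,
\[
e^{-R(n)}f(n)=\sum_{j\in J}\hat\lambda_j^{\,n}\psi_j(n)\qquad(n_0\le n<n_0+H+d).
\]
Here the $\psi_j$ are holomorphic and bounded by $N^{O(1)}$ on $|x-n_0|\le N^{1/(2\rho)}$, because the nonlinear part of $\vartheta_j$ is real at $n_0$ and has derivative $O(N^{-1/\rho})$.

Replace each $\psi_j$ by its Taylor polynomial at $n_0$ of degree less than $m$. For a suitable $m$ depending only on $f$, we get
\[
e^{-R(n_0+h)}f(n_0+h)=u(H+h)+O(N^{-b-1})\qquad(0\le h<H+d).
\]
The sequence $u$ solves the fixed recurrence $\prod_{\hat\lambda}(\sigma-\hat\lambda)^mu=0$, where the product is over the distinct $\hat\lambda_j$, $j\in J$. This recurrence is nondegenerate. It has a normal form in which $T$ is polynomial, $U=0$, and all indices form one level with $R=0$. So $u$ is exactly the first coordinate of $\Phi_{H,\tilde c}$ for this recurrence, for some vector $\tilde c$.

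The choice of $b$ gives $\|\tilde c\|\ge N^{-b}H^{-O(1)}$. At each zero $n_0+h$ of $f$ with $0\le h<H$, we therefore have
\[
|u(H+h)|/\|\tilde c\|\le H^{O(1)}/N .
\]
Let $C''$ be the constant of Proposition \ref{key} for the fixed recurrence, and choose $C'>C''$. The right side is then at most $\exp(-(\log H)^{C''})$. Since Proposition \ref{key} is uniform in the unit vector, there are at most $(\log H)^{C''}$ such $h$.

Thus the zeros of $f$ satisfy the bound of Theorem \ref{main}.

\subsection{Arbitrary recurrences over number fields}\label{sections}
By \eqref{rows}, the $j$th block of the first row of $T$ is nonzero. Comparing leading terms in the last row of \eqref{gauge} then shows that $\lambda_j$ is a root of a nonzero polynomial over $K$ of degree at most $d$. Let $q$ be any common multiple of the orders of all roots of unity of degree at most $d^2[K:\QQ]$. We claim that each section $g(n)=f(qn+a)$ satisfies a nondegenerate recurrence of order at most $d$.

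Put $A_q(x)=A(qx+a+q-1)\cdots A(qx+a)$, define $B_q$ in the same way, and put $T_q(x)=T(qx+a)$. Let $r_0=(1,0,\dots,0)$ and $r_{h+1}=\sigma(r_h)A_q$, so that $g(n+h)=r_h(n)v(qn+a)$ for large $n$. The first linear dependence over $K(x)$ among $r_0,r_1,\dots$ gives a recurrence for $g$ of order $d'\le d$. By minimality, its extreme coefficients are nonzero. Mark its companion matrix and normal form with the symbol $\flat$.

Let $Y$ be the matrix with rows $r_0,\dots,r_{d'-1}$. Then $\sigma(Y)A_q=A^\flat Y$. So the matrix $\tilde Y=(T^\flat)^{-1}YT_q$ has rank $d'$ and satisfies $\sigma(\tilde Y)B_q=B^\flat\tilde Y$. Each block row $l$ of $\tilde Y$ contains a nonzero block, say in block column $j$. Comparing leading terms in that block gives
\[
\mu_l^\flat=q\mu_j,\qquad\lambda_l^\flat=q^{q\mu_j}\lambda_j^q .
\]
So a quotient of two numbers $\lambda^\flat$ with equal $\mu^\flat$ has the form $(\lambda_j/\lambda_{j'})^q$. By the choice of $q$, it is a root of unity only if it equals $1$. This proves the claim.

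By \S\ref{nondeg}, each section is either eventually zero, or satisfies \eqref{lower} and the bound of Theorem \ref{main}. The recurrence bounds $|g(n+h)|$, for $h<d$, by $n^{O(1)}\max_{h<d'}|g(n+h)|$. This proves Theorem \ref{growth}, and it proves Theorem \ref{main} over number fields.

\subsection{Arbitrary fields}
We may assume that $K$ is finitely generated and contained in $\CC$. Write $K=\QQ(t_1,\dots,t_s,\alpha)$, where the $t_i$ are algebraically independent and $\alpha$ has degree $\delta$ over $\QQ(t)$. Choose $q$ as in \S\ref{sections}, for all number fields of degree at most $2\delta$ at once. It suffices to bound the zeros of a section $g(n)=f(qn+a)$ that is not eventually zero.

As in \S\ref{sections}, $g$ satisfies a recurrence over $K$ with nonzero extreme coefficients. Choose $n_1$ so that the recurrences for $f$ and $g$ hold for $n\ge n_1$, and so that all complex roots of their extreme coefficients have modulus less than $n_1$. Choose $n_2\ge n_1$ with $g(n_2)\ne0$. Let $\mathcal O\subset K$ be the ring generated by $g(n_2)$, the coefficients of both recurrences, and the $f(n)$ with $n<n_1+d$.

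Take $t^*\in\QQ(i)^s$ close to $t$, and let $\alpha^*$ be the root near $\alpha$ of the specialized minimal polynomial. This defines a homomorphism $*$ from $\mathcal O$ to a number field of degree at most $2\delta$. It moves the generators of $\mathcal O$ as little as we wish. So we can arrange that $g(n_2)^*\ne0$, and that the specialized extreme coefficients still have all their roots in $|x|<n_1$. The homomorphism then extends to $\mathcal O[p_d(n)^{-1}:n\ge n_1]$, which contains every $f(n)$.

The sequence $f^*$ satisfies a recurrence of order $d$ over a number field of degree at most $2\delta$. Its section $g^*$ is not eventually zero, because its recurrence can be run backwards to $n_2$. By \S\ref{sections}, the zeros of $g^*$ satisfy the required bound. Every zero of $g$ is a zero of $g^*$, so Theorem \ref{main} follows. \qed

\section{Zeros modulo $p$}\label{modp}

Bell, Burris and Yeats \cite[\S4]{BBY} conjectured that $\{n:p\mid f(n)\}$ is $p$-automatic whenever $f$ is an integer-valued holonomic sequence and $p$ is prime.

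\begin{prop}
This conjecture is false for every prime $p$.
\end{prop}

\begin{proof}
The polynomial $t^2-t+p$ is irreducible over $\QQ$. By Hensel's lemma it has roots $\alpha\equiv1$ and $\beta\equiv0\pmod p$ in $\ZZ_p$. Put
\[
f(n)=\left(\alpha\binom\alpha n+\beta\binom\beta n\right)\prod_{j=0}^{n-1}(pj+1).
\]
This sequence is holonomic, rational and $p$-integral. It is integral at the other primes too, because $\alpha$ and $\beta$ are algebraic integers and $\prod_{j<n}(pj+1)/n!=(-p)^n\binom{-1/p}{n}$. So $f(n)\in\ZZ$, and $f(n)\equiv\binom\alpha n\pmod p$.

Let $\alpha=\sum\alpha_kp^k$ be the $p$-adic expansion. By Lucas's theorem, for $1\le a<p$ we have $p\mid f(ap^k)$ if and only if $\alpha_k<a$. Membership of $ap^k$ in a $p$-automatic set is eventually periodic in $k$. So the conjecture would make the digits $\alpha_k$ eventually periodic. Then $\alpha$ would be rational, which it is not.
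\end{proof}

\end{document}
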